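\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\mathbf{D}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\Fd}{\mathfrak{d}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\ar}{\alpha_{\mathrm r}}
\newcommand{\ag}{\alpha_{\mathrm g}}
\newcommand{\ddbl}{d_{\mathrm{dbl}}}
\newcommand{\dsle}{d_{\SLE}}
\newcommand{\dpath}{d_{\mathrm{path}}}
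\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inr}{inrad}
\DeclareMathOperator{\Leb}{Leb}

\title[Exponent bounds in non-simple CLE gaskets]{Upper bounds for the resistance and chemical distance exponents in non-simple conformal loop ensemble gaskets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Miller and Yuan showed that the $\CLE_{\kappa'}$ gasket, $\kappa'\in(4,8)$, carries a unique resistance form, and that its scaling exponent $\ar$ is at most $1+2/\kappa'$. We replace this bound, for every $\kappa'$, by a strictly smaller number defined through an explicit integral operator. The same number bounds the exponent $\ag$ of the geodesic metric. For $\kappa'=6$ we prove $\ar\le 1.0857$ and $\ag<5/4$. For critical site percolation on the triangular lattice, it follows that the shortest crossing of a box of size $n$ has expected length $o(n^{5/4})$, and that the walk dimension of the incipient infinite cluster is less than $3$. The proof decomposes the gasket recursively into chains of bubbles and computes the first moment of the recursion by conformal welding.
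\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm}

\section{Introduction}

\subsection{Overview}

For $\kappa'\in(4,8)$, the conformal loop ensemble $\CLE_{\kappa'}$ is a random family of non-crossing loops that touch themselves and one another. Its gasket is the continuum model of a critical FK cluster, with $\kappa'=6$ corresponding to percolation. Miller and Yuan \cite{MY} proved that, up to a constant factor, there is exactly one resistance form on the gasket that is locally determined, translation invariant and scale covariant. The associated diffusion is the $\CLE_{\kappa'}$ Brownian motion. Their main theorem \cite[Theorem~1.2]{MY} also locates the scaling exponent $\ar$ of the form:
\begin{equation}\label{eq:known}
\ddbl\le \ar\le \dsle,\qquad\text{where}\quad \ddbl=1+\frac{\kappa'}8-\frac6{\kappa'},\quad \dsle=1+\frac2{\kappa'} .
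\end{equation}
This exponent determines the speed of the diffusion. The gasket also carries a canonical geodesic metric \cite{MYgeo}, whose exponent we denote by $\ag$.

The purpose of this paper is to improve the upper bound in \eqref{eq:known}. That bound corresponds to sending all of the current along the outer boundary of a loop, and we use a better route. Take a domain with two marked boundary points and remove the loops that touch one of its two sides. A chain of smaller domains remains along the other side, and any current can be routed through this chain. We repeat the operation in each smaller domain, each time exchanging the roles of the two sides. When $\kappa'=6$ we also split the current between two disjoint chains at every step. On an independent Liouville quantum gravity (LQG) surface all the domains are quantum disks, and one step of the recursion becomes an explicit integral operator in one variable.

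\subsection{Main results}

Throughout, we write
\[
a=\kappa'/4\in(1,2),\qquad \beta=\pi/a,\qquad \kappa=\gamma^2=16/\kappa' .
\]
Define positive functions on $(0,\infty)$ by
\begin{equation}\label{eq:kernel}
\begin{gathered}
\phi(y)=\frac{1-y^a}{1-y},\qquad \lambda(z)=\frac{\sin\beta}{\pi(1+2z\cos\beta+z^2)},\\
k(z)=\frac{a|\sin\pi a|}{\sin\beta}\int_0^\infty\lambda(z/t)\lambda(t)\,t^{a-2}\,dt .
\end{gathered}
\end{equation}
For $q\in(a-1,1]$, let $\theta=q+1-a$ and $g_q(y)=\min(1,y^{-\theta})$, and set
\begin{equation}\label{eq:S}
S_qg(y)=\int_0^\infty k(ry)\,\frac{r^{\theta-1}g(r)}{\phi(r)^2}\,dr,\qquad
\rho(q)=\limsup_{n\to\infty}\big(S_q^ng_q(1)\big)^{1/n}.
\end{equation}
Finally, let
\[
d(q)=\Big(1+\frac1a\Big)q-\frac{q^2}{2a},\qquad d_*(\kappa')=\inf\{d(q): q\in(a-1,1],\ \rho(q)<1\}.
\]
The function $d$ is increasing on $[a-1,1]$, with $d(a-1)=\ddbl$ and $d(1)=\dsle$.

\begin{theorem}\label{thm:general}
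For every $\kappa'\in(4,8)$ we have
\[
\ar\le\ag\le d_*(\kappa')<\dsle .
\]
\end{theorem}

In the case of percolation, \eqref{eq:known} reads $3/4\le\ar\le4/3$. Here we obtain the following.

\begin{theorem}\label{thm:six}
For $\kappa'=6$ we have
\[
\ar\le 1.0857\qquad\text{and}\qquad \ag\le d_*(6)\le\frac{539}{432}<\frac54 .
\]
\end{theorem}

\DJ ankovi\'c, Markering, Miller and Yuan \cite[Corollaries~1.2 and~1.4]{DMMY} identified $\ar$ and $\ag$ with the resistance and chemical distance exponents of the lattice model. They also showed that the incipient infinite cluster (IIC) has walk dimension $d_w=91/48+\ar$ and spectral dimension $91/(24d_w)$. Theorem~\ref{thm:six} therefore has the following consequence.

\begin{corollary}
Consider critical site percolation on the triangular lattice. Conditionally on a left-right crossing of an $n\times n$ rhombus, the expected resistance between the two sides is at most $n^{1.0857+o(1)}$, and the expected length of the shortest crossing is at most $n^{539/432+o(1)}$. The IIC has walk dimension less than $2.982$ and spectral dimension greater than $1.271$.
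\end{corollary}

We do not improve the lower bound in \eqref{eq:known}. In particular, we do not decide the Alexander--Orbach conjecture in the plane, which would correspond to $\ar=91/96$.

\subsection{Related work}

\subsubsection*{Resistance}
For $\kappa'=6$, the interval $[3/4,4/3]$ is the one recorded in \cite[Section~1.4]{DMMY}. It gives $1.174$ as a lower bound for the spectral dimension. Simulations put the spectral dimension near $1.318$, that is, $\ar\approx0.98$; see \cite[Section~1.2]{DMMY}.

\subsubsection*{Chemical distance}
Determining the chemical distance exponent of planar percolation is a problem of Schramm \cite[Problem~3.3]{Sch}. Aizenman and Burchard \cite{AB} showed that it exceeds $1$. Damron, Hanson and Sosoe \cite{DHS} used shortcuts around the lowest crossing to gain a small power of $n$ over its length. Their result gives $\ag<4/3$, and hence $\ar<4/3$, with an unspecified gap. The exponent $\ag$ for general $\kappa'$ is introduced, and compared with $\ddbl$ and $\dsle$, in \cite{MYgeo}. We know of no earlier numerical bound below $4/3$ for either percolation exponent. Simulations give $\ag\approx1.131$.

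\subsubsection*{Methods}
Conformal welding was used to compute the backbone exponent in \cite{NQSZ}, and exact formulas for $\SLE_\kappa(\rho_-;\rho_+)$ in \cite{AHS2}. The branching structure of CLE explorations on LQG was developed in \cite{MSW}. We pass from quantum to Euclidean exponents by a first moment form of the KPZ relation \cite{DS}. Splitting the current is an instance of the method of random paths; see \cite{LP}. The proof of Lemma~\ref{lem:fat} follows the independence across scales scheme of \cite{AMY}, as it is applied in \cite{MY}.

\subsection{Outline}
Section~\ref{sec:prelim} states the results that we take from the literature. In Section~\ref{sec:bubbles} we define the recursion and bound $\ar$ and $\ag$ in terms of a weighted sum over its domains. Section~\ref{sec:transfer} controls this sum by an integral operator. In Section~\ref{sec:contraction} we show that the operator contracts, which completes the proofs.

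\subsection*{Notation}
We write $\diam$, $\inr$ and $\dim$ for Euclidean diameter, inradius and Hausdorff dimension. We let $A_{z,j}=B(z,2^{-j})\setminus\overline B(z,2^{-j-1})$. For $K\subseteq\D$, $\CQ_j(K)$ is the set of half-open dyadic squares of side $2^{-j}$ that meet $K$. The Mellin transform of $g$ is $\widetilde g(\sigma)=\int_0^\infty y^{\sigma-1}g(y)\,dy$. The symbol $\Gamma$ is reserved for the gamma function.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conformal loop ensembles}\label{sec:cle}

We work in the setting of \cite[Section~1.2]{MY}. Take a nested $\CLE_{\kappa'}$ in $\D$, let $\CL$ be its outermost loop around $0$, and let $\Upsilon$ be the gasket inside $\CL$. A path is \emph{admissible} if it crosses no loop, and $\dpath(x,y)$ is the infimum of the diameters of admissible paths from $x$ to $y$. The space $(\Upsilon,\dpath)$ is compact and comes with a projection $\Pi$ to the plane. As in \cite{MY}, admissible paths are regarded as continuous paths in $\Upsilon$.

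\subsubsection*{Exploration}
Let $D$ be a simply connected domain carrying a $\CLE_{\kappa'}$. Mark two boundary points $x,y$, and call the two boundary arcs between them the \emph{first} and the \emph{second side}. The loops can be generated as follows \cite{She,IG3}; see \cite[Section~2.2.1]{MY}. Run an $\SLE_{\kappa'}(\kappa'-6)$ curve $\eta'$ from $x$ to $y$, with force point next to $x$ on the second side. Each excursion of $\eta'$ from the second side cuts off a \emph{pocket}. The excursion is completed to a loop by a conditionally independent $\SLE_{\kappa'}$ in the pocket, which we call the \emph{closing curve}. The remaining components carry conditionally independent copies of $\CLE_{\kappa'}$.

Let $\eta$ be the part of the outer boundary of $\eta'$ that faces the first side. By duality \cite{IG1} and reversibility \cite{IG2}, $\eta$ is an $\SLE_\kappa(\kappa-4;2-\kappa)$, with the weight $\kappa-4$ on the first side. It is a simple curve, and it meets the first side in a nowhere dense perfect set.

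\subsubsection*{Contact points}
Almost surely, any two distinct loops $\CL_1,\CL_2$ of the non-nested CLE inside $\CL$ satisfy
\begin{equation}\label{eq:contact}
\dim(\CL_1\cap\CL_2)\le\ddbl .
\end{equation}
This is the dimension computed in \cite[Theorems~1.1 and~1.5]{MW}. The comparison between intersecting loops and the flow lines considered there is in \cite[Section~3.1]{AMYtight}.

\subsubsection*{Partial explorations}
Let $\CG_{z,j}$ be generated by the loops that are not contained in $B(z,3\cdot2^{-j})$, followed until they hit $B(z,2\cdot 2^{-j})$. Given $\CG_{z,j}$, the unexplored part is a multichordal CLE \cite[Theorem~1.11]{AMY}. Call the scale $j$ \emph{$r$-separated} if the loose ends of the exploration are at mutual distance at least $r2^{-j}$. We use three facts, which are also the ones behind \cite[Lemmas~4.3 and~4.7]{MY}.
\begin{enumerate}[(P1)]
\item For each $b>1$ there are $r,c>0$ such that, whenever $B(z,2^{-j_0})\subseteq\D$, the probability that more than $n/10$ of the scales $j_0<j\le j_0+n$ are not $r$-separated is at most $ce^{-bn}$ \cite[Lemma~4.4]{AMY}.
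\item Away from the boundary, the multichordal CLE law is continuous in total variation under Carath\'eodory convergence of the marked domain \cite[Proposition~6.1]{AMY}.
\item In a multichordal CLE, almost surely each gasket is cut between the two boundary circles of a given annulus by finitely many loops and chords \cite[Lemma~5.14]{AMY}.
\end{enumerate}

\subsection{The resistance form and the geodesic metric}

Let $(\CE,\CF)$ be the resistance form on $\Upsilon$. The functions in $\CF$ are continuous and separate points. Each region $U$ in the class $\mathfrak C$ of \cite{MY} has an internal form $\CE^U$ with resistance metric $R^U$. For $f\in\CF$ and disjoint $U_1,\dots,U_m\in\mathfrak C$,
\begin{equation}\label{eq:energy}
|f(x)-f(y)|^2\le R^U(x,y)\,\CE^U(f,f),\qquad \sum_i\CE^{U_i}(f,f)\le\CE(f,f).
\end{equation}
The second inequality is a consequence of \cite[Lemma~3.5]{MY}.

Call $B(z,2^{-i})$ \emph{$M$-good} if $\Pi^{-1}(B(z,2^{-i-1}))$ is covered by at most $M$ path-connected sets $K_l\subseteq\Pi^{-1}(B(z,2^{-i}))$ with the following property. Each $K_l$ lies in the closure of a region $U_l\in\mathfrak C$ contained in $B(z,2^{-i})$, and $R^{U_l}\le M2^{-i\ar}$ on $K_l\times K_l$. Scale covariance turns \cite[Proposition~4.9 and Lemma~4.10]{MY} into the following statement.

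\begin{proposition}\label{prop:good}
For each $b>0$ there are $M,c$ such that the following holds. If $B(z,2^{-j})\subseteq\D$, then with probability at least $1-ce^{-bn}$ one of the balls $B(z,2^{-i})$, $j\le i\le j+n$, is $M$-good.
\end{proposition}

Let $\Fd$ be the geodesic metric on $\Upsilon$. By \cite[Proposition~1.9]{MYgeo} (restated as \cite[Proposition~2.8]{MY}) and the Borel--Cantelli lemma, for each compact $K\subseteq\D$ and $\delta>0$ there is almost surely a finite $C$ with
\begin{equation}\label{eq:holder}
C^{-1}\dpath^{\ag+\delta}\le\Fd\le C\dpath^{\ag-\delta}\qquad\text{on }\Pi^{-1}(K).
\end{equation}

\subsection{Quantum disks}\label{sec:lqg}

We refer to \cite[Section~2]{AHS1} for the definitions. Let $\CM$ be the infinite measure on two-pointed $\gamma$-LQG disks of weight $2$. Write $\ell_1,\ell_2$ for the quantum lengths of the two sides, and $\ell=\ell_1+\ell_2$. We normalize $\CM$ so that $(\ell_1,\ell_2)$ has density $\ell^{-1-a}/\Gamma(-a)$. Given the lengths, the quantum area is $\ell^2$ times a variable with a fixed law and finite mean \cite{AG}. Integrating in the variables $\ell$ and $\tau=\ell_1/\ell$ gives
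\begin{equation}\label{eq:Phi}
\Phi(\mu_1,\mu_2):=\CM[1-e^{-\mu_1\ell_1-\mu_2\ell_2}]=a\int_0^1(\tau\mu_1+(1-\tau)\mu_2)^{a-1}d\tau=\frac{\mu_1^a-\mu_2^a}{\mu_1-\mu_2}.
\end{equation}
In particular $\Phi(1,y)=\phi(y)$.

Up to a constant factor, the measure $\CN$ on disks of weight $\gamma^2-2$ is obtained as follows. Sample $\mathsf t$ from Lebesgue measure on $(0,\infty)$, and concatenate the atoms (the \emph{beads}) of a Poisson process with intensity $\Leb_{[0,\mathsf t]}\times\CM$. The side lengths of the chain are the sums of those of the beads. Hence $\CN[e^{-\mu_1\ell_1-\mu_2\ell_2}]=1/\Phi(\mu_1,\mu_2)$. We need three further facts.

\begin{enumerate}[(Q1)]
\item Cut a sample of $\CM$ by an independent $\SLE_\kappa(\kappa-4;2-\kappa)$ curve $\eta$. Let $\mathcal C$ be the surface between $\eta$ and the first side, and let $r$ be the length of the second side of the disk. Then $(\mathcal C,r)$ has law
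\[
\CN(d\mathcal C)\,m(\ell_2(\mathcal C),r)\,dr,
\]
where $m\ge0$ is homogeneous of degree $1-2a$. This is \cite[Theorem~2.2]{AHS1} with weights $\gamma^2-2$ and $4-\gamma^2$. The function $m$ is a multiple of the boundary length density for weight $4-\gamma^2$.
\item Weight $\CM$ by $\ell_1$, add a marked point sampled from quantum length on the first side, and embed the surface in $\h$ with the marked points at $0,\infty,1$. The law of the field is then a multiple of the Liouville field measure $\mathrm{LF}$ with three boundary insertions of size $\gamma$ \cite[Section~2]{AHS2}. Under $\mathrm{LF}$ the field is the sum of a free boundary Gaussian free field (GFF), a deterministic function continuous in $\h$, and an independent constant with a positive density.
\item Let $h^0$ be a zero boundary GFF on a domain $U$, let $\mathcal A_{h^0}$ be its area measure, and let $K\subseteq U$ be compact. For $q\in(0,1]$ there is $c>0$ such that $\mathbf E[\mathcal A_{h^0}(B(z,r))^{q/2}]\ge cr^{d(q)}$ whenever $B(z,r)\subseteq K$. This is the multifractal scaling of Gaussian multiplicative chaos \cite[Chapter~3]{BP}, since $d(q)=(2+\frac{\gamma^2}2)\frac q2-\frac{\gamma^2}{2}(\frac q2)^2$.
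\end{enumerate}

\section{The bubble decomposition}\label{sec:bubbles}

In this section we reduce the main results to an estimate which involves only the geometry of the loops.

\subsection{Setup and main statement}\label{sec:setup}

We define a tree of domains, called \emph{bubbles}. Each bubble $D$ has two marked points $x_D,y_D$ and a first and a second side. The root $D_0$ is the component of the complement of $\CL$ that contains $0$, with marked points chosen as a function of $\CL$. Given a bubble $D$, run the exploration of Section~\ref{sec:cle} in $D$.
\begin{itemize}
\item The \emph{children of type I} are the components between $\eta$ and the first side of $D$.
\item When $\kappa'=6$, the \emph{children of type II} are the components between a closing curve and the second side of $D$.
\end{itemize}
Each child is attached to $\partial D$ along an arc, and we mark the endpoints of this arc. This arc is declared to be the \emph{second} side of the child. The newly drawn arc is its \emph{first} side.

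Fix $p\in(0,1]$, with $p=1$ unless $\kappa'=6$. When $p=1$ we use only children of type I. Set $w(D_0)=1$, and let $w(D')=p\,w(D)$ or $(1-p)w(D)$ according to whether the child $D'$ of $D$ has type I or II. Let $\CB_n$ be the set of bubbles of generation $n$.

\begin{proposition}\label{prop:criterion}
We have $\ar\le\ag$. Suppose moreover that $d\ge\ddbl$ and that almost surely, for every compact $K\subseteq D_0$,
\begin{equation}\label{eq:criterion}
\sum_{D\in\CB_n,\ D\subseteq K}w(D)^2\inr(D)^d\to0\qquad\text{as }n\to\infty .
\end{equation}
Then $\ar\le d$. If $p=1$, then also $\ag\le d$.
\end{proposition}

The bubbles in $\CB_n$ are disjoint and carry conditionally independent CLEs. A bubble $D\Subset D_0$ is a Jordan domain, and every loop that meets $D$ is contained in $\overline D$. Its boundary is admissible, so we view it as a closed curve in $\Upsilon$ passing through $x_D$ and $y_D$. The boundary of a child is contained in the union of the boundary of its parent and the loops drawn by the exploration. By induction, $\partial D$ is covered by loops that do not meet $D$.

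Let $Z_{\rm I}(D)$ be the first side of $D$ minus the open arcs along which the children of type I are attached. Define $Z_{\rm II}(D)$ in the same way for the second side and the children of type II.

\begin{lemma}\label{lem:pinch}
Almost surely, $\dim Z_{\rm I}(D)\le\ddbl$ for every bubble $D\Subset D_0$. If $\kappa'=6$, the same holds for $Z_{\rm II}(D)$. With positive probability, $\CB_2$ contains a bubble $D_*\Subset D_0$.
\end{lemma}

\begin{proof}
A point of $Z_{\rm I}(D)\setminus\{x_D,y_D\}$ lies on an excursion of $\eta'$, hence on a loop that meets $D$. It also lies on a loop that does not meet $D$. So \eqref{eq:contact} applies.

The same argument covers the points of $Z_{\rm II}(D)$ that lie on closing curves. The other points of $Z_{\rm II}(D)$ are those where $\eta'$ hits the second side. For $\kappa'=6$, the curve $\eta'$ is an $\SLE_6$ whichever side is called the first. Given $D$, this set therefore has the law that $Z_{\rm I}(D)$ would have with the sides exchanged. Its dimension is thus at most $\ddbl$.

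For the last claim, let $D$ be a child of $D_0$ of type I. Its first side contains an arc lying in $D_0$. After mapping $D$ to $\h$, the set $Z_{\rm I}(D)$ is scale invariant in law, so it meets the interior of this arc with positive probability. It is also perfect and nowhere dense. Hence arbitrarily small children of $D$ accumulate at any such point.
\end{proof}

\subsection{Oscillation bounds}

For a continuous function $f\colon\Upsilon\to\R$ and a planar set $A$, let $V_f(A)$ be the Lebesgue outer measure of $f(\Pi^{-1}(A))$. This set function is monotone and countably subadditive.

\begin{lemma}\label{lem:osc}
Let $K\subseteq\D$ be compact. Almost surely the following hold.
\begin{enumerate}[(i)]
\item If $f\in\CF$ and $\alpha<\ar$, then $\sum_{j\ge-1}2^{j\alpha}\sum_{Q\in\CQ_j(K)}V_f(Q)^2<\infty$.
\item If $f$ is Lipschitz for $\Fd$ and $\alpha<\ag$, then $\sup_{j\ge-1}\max_{Q\in\CQ_j(K)}2^{j\alpha}V_f(Q)<\infty$.
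\end{enumerate}
In both cases, $V_f(Z)=0$ for every $Z\subseteq K$ with $\dim Z<\alpha$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ and apply Proposition~\ref{prop:good} with $b=2/\delta$ at the center $z_Q$ of each square. By the Borel--Cantelli lemma, for all large $j$ and all $Q\in\CQ_j(K)$ there is $i\in[(1-\delta)j,j-2]$ such that $B(z_Q,2^{-i})$ is $M$-good. Then $V_f(Q)$ is at most the sum of the oscillations of $f$ on the sets $K_l$.

For (i), let $U(Q)$ be the region $U_l$ in which $f$ has the largest energy. By \eqref{eq:energy},
\[
V_f(Q)^2\le M^32^{-(1-\delta)j\ar}\CE^{U(Q)}(f,f).
\]
The balls $B(z_Q,2^{-(1-\delta)j})$ can be split into $O(2^{2\delta j})$ families, each consisting of balls with disjoint closures. Using \eqref{eq:energy} again,
\[
\sum_{Q\in\CQ_j(K)}V_f(Q)^2\le C\,2^{2\delta j-(1-\delta)j\ar}\CE(f,f).
\]
Taking $\delta$ small proves (i). For (ii), each $K_l$ has $\dpath$-diameter at most $2\cdot2^{-(1-\delta)j}$, and we apply \eqref{eq:holder}.

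Finally, cover $Z$ by distinct dyadic squares $Q_i$ whose side lengths $s_i$ make $\sum s_i^\alpha$ as small as we wish. In case (ii), $\sum V_f(Q_i)\le C\sum s_i^\alpha$. In case (i), the Cauchy--Schwarz inequality gives $\sum V_f(Q_i)\le C(\sum s_i^\alpha)^{1/2}$.
\end{proof}

\subsection{Bubbles contain large balls}

\begin{lemma}\label{lem:fat}
Let $K\subseteq\D$ be compact and $\delta>0$. Almost surely there is $c>0$ such that $\inr(D)\ge c\diam(D)^{1+\delta}$ for every bubble $D\Subset D_0$ contained in $K$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$, let $F_{z,j}$ be the event that every path crossing $A_{z,j}$ meets an arc of a loop which is contained in $A_{z,j}$ and disconnects a ball of radius $\varepsilon2^{-j}$ from $\infty$. This event belongs to $\CG_{z,j+3}$.

Consider a multichordal CLE in a fixed marked domain containing $B(z,2^{1-j})$. Apply (P3) to a thinner concentric annulus and to the finitely many gaskets that are large enough to cross it. This gives finitely many non-trivial arcs in $A_{z,j}$ whose union meets every crossing of $A_{z,j}$. Each non-trivial arc of an $\SLE_{\kappa'}$ type curve disconnects some ball from $\infty$. So the probability of $F_{z,j}$ tends to $1$ as $\varepsilon\to0$. By (P2), compactness and scaling, the convergence is uniform in $j$ and over $r$-separated marked domains, as in \cite[Lemma~4.7]{MY}.

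Fix $b>1$ and take $r$ from (P1). Choose $\varepsilon$ so that $\mathbf P[F_{z,j}^c\mid\CG_{z,j}]\le e^{-4b}$ whenever $j$ is $r$-separated. Outside an event of probability $ce^{-bn}$, some residue class modulo $3$ contains at least $3n/10$ separated scales in $(j_0,j_0+n]$. We condition successively within each class. It follows that the probability that $F_{z,j}$ fails for all $j\in(j_0,j_0+n]$ is at most $(c+3)e^{-bn}$.

Now take $b$ large and use the Borel--Cantelli lemma. For all large $j_0$ and all $z\in2^{-(1+\delta)j_0-3}\mathbf Z^2$ near $K$, the event $F_{z,j}$ occurs for some $j\in(j_0,(1+\delta)j_0]$. Suppose that $\diam(D)\ge2^{1-j_0}$, and let $z$ be a grid point nearest to some point of $D$. Then $D$ contains a crossing of $A_{z,j}$, so it meets one of the arcs above. The loop containing this arc lies in $\overline D$. Since $D$ is a Jordan domain, it contains the corresponding ball. Thus $\inr(D)\ge\varepsilon2^{-(1+\delta)j_0}$.
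\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Take a non-trivial $\Fd$-geodesic whose projection lies in a compact subset of $\D$. By \eqref{eq:holder}, the projection has dimension at most $\ag$. If $\ag<\ar$, then by Lemma~\ref{lem:osc} every $f\in\CF$ maps the geodesic to a connected null set, that is, to a point. This is impossible because $\CF$ separates points. Hence $\ar\le\ag$.

Assume \eqref{eq:criterion}, and suppose that $\ar>d$. Choose $\delta>0$ so that $\alpha=d(1+\delta)$ satisfies $\alpha+2\delta<\ar$. The exponents are deterministic, so we may work on the event that the bubble $D_*$ of Lemma~\ref{lem:pinch} exists. Let $K=\overline{D_*}$. For a bubble $D\subseteq D_*$, put $\omega(D)=|f(x_D)-f(y_D)|$, where $f\in\CF$ is chosen so that $\omega(D_*)>0$.

If $u$ is continuous on $[0,1]$ and $Z$ is the complement of disjoint open intervals $(s_i,t_i)$, then
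\[
|u(1)-u(0)|\le\Leb(u(Z))+\sum_i|u(t_i)-u(s_i)| .
\]
Indeed, make $u$ linear on each interval and apply the intermediate value theorem. We use this for $f$ along the sides of $D$. By Lemmas~\ref{lem:pinch} and~\ref{lem:osc}, the sets $Z_{\rm I}(D)$ and $Z_{\rm II}(D)$ contribute nothing. So $\omega(D)$ is at most the sum of $\omega$ over the children of type I. For $\kappa'=6$, it is also at most the sum over the children of type II. Averaging with weights $p$ and $1-p$ and iterating, we get
\begin{equation}\label{eq:chain}
0<w(D_*)\,\omega(D_*)\le\sum_{D\in\CB_n,\ D\subseteq D_*}w(D)V_f(\overline D)\qquad(n\ge2).
\end{equation}
The square of the right side is at most
\[
\Big(\sum_D w(D)^2\diam(D)^\alpha\Big)\Big(\sum_D\diam(D)^{-\alpha}V_f(\overline D)^2\Big).
\]
The first factor tends to $0$ by Lemma~\ref{lem:fat} and \eqref{eq:criterion}. For the second, group the bubbles according to the $j$ with $\diam(D)\in(2^{-j-1},2^{-j}]$. Each such $\overline D$ is covered by at most four squares of $\CQ_j(K)$. The bubbles are disjoint, so by Lemma~\ref{lem:fat} each square is used at most $C2^{2\delta j}$ times. The second factor is therefore at most
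\[
C\sum_j2^{j(\alpha+2\delta)}\sum_{Q\in\CQ_j(K)}V_f(Q)^2 .
\]
This is finite by Lemma~\ref{lem:osc}(i) and does not depend on $n$, contradicting \eqref{eq:chain}.

Finally, let $p=1$ and suppose that $\ag>d$. Take $\alpha=d(1+\delta)<\ag$ and $f=\Fd(x_{D_*},\cdot)$. Then \eqref{eq:chain} holds for the same reason, with $w\equiv1$. By Lemmas~\ref{lem:osc}(ii) and~\ref{lem:fat}, $V_f(\overline D)\le C\inr(D)^d$. This contradicts \eqref{eq:criterion}.
\end{proof}

\section{The transfer operator}\label{sec:transfer}

We now bound the sum in \eqref{eq:criterion} by placing an independent quantum disk on $D_0$.

\subsection{Setup and main statement}

Fix $q\in(a-1,1]$, and recall that $\theta=q+1-a$. For $g\ge0$ on $(0,\infty)$, let
\[
Tg(y)=\int_0^\infty k(y/t)\,\frac{t^{2a-3}g(t)}{\phi(t)^2}\,dt,\qquad Jg(y)=y^{-\theta}g(1/y).
\]
Since $\phi(1/r)=r^{1-a}\phi(r)$, we have $TJ=S_q$. With $p$ as in Section~\ref{sec:setup}, set
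\[
L=p^2S_q+(1-p)^2JT^2J .
\]

\begin{proposition}\label{prop:transfer}
If $\sum_nL^ng_q(1)<\infty$, then \eqref{eq:criterion} holds with $d=d(q)$.
\end{proposition}

We will use two classical integrals:
\begin{align}
\chi(x)&:=\int_0^\infty z^x\lambda(z)\,dz=\frac{\sin\beta x}{\sin\pi x}, && |x|<1,\label{eq:chi}\\
A(s)&:=\int_0^\infty\frac{y^{s-1}}{\phi(y)}\,dy=\frac{\pi\sin\beta}{a\sin(\beta s)\sin(\beta(s+1))}, && 0<s<a-1 .\label{eq:A}
\end{align}
We keep the names $\chi$ and $A$ for the meromorphic extensions. By \eqref{eq:kernel} and \eqref{eq:chi}, the kernel $k$ is bounded and continuous, and
\begin{equation}\label{eq:v}
v(\sigma):=\widetilde k(\sigma)=\frac{a|\sin\pi a|}{\sin\beta}\,\chi(1-\sigma)\,\chi(\sigma+a-2),\qquad 0<\sigma<3-a .
\end{equation}
A beta integral and the reflection formula give, for $-a<\sigma<1-a$,
\begin{equation}\label{eq:moment}
\CM[e^{-\ell_1}\ell_2^{-\sigma}]=\frac{\Gamma(1-a-\sigma)\Gamma(1-\sigma)\Gamma(a+\sigma)}{\Gamma(-a)\Gamma(1+a)}=\frac{-\pi\sin\pi a}{\Gamma(\sigma)\sin(\pi\sigma)\sin(\pi(\sigma+a))}.
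\end{equation}

\subsection{One step of the recursion}

We first identify the function $m$ of (Q1).

\begin{lemma}\label{lem:m}
For $\mu,u>0$,
\[
\int_0^\infty e^{-\mu r}m(u,r)\,dr=\int_0^\infty k(\mu/t)\,t^{2a-3}e^{-tu}\,dt .
\]
\end{lemma}

\begin{proof}
Let $\widehat m(\sigma)=\int_0^\infty m(1,r)r^{-\sigma}dr$. Take $2-2a<\sigma<1-a$, and put $s=\sigma+2a-2\in(0,a-1)$. By (Q1) and homogeneity,
\[
\CM[e^{-\ell_1}\ell_2^{-\sigma}]=\widehat m(\sigma)\,\CN[e^{-\ell_1}\ell_2^{-s}]=\widehat m(\sigma)A(s)/\Gamma(s).
\]
We have $\sin\beta s=-\sin\beta(\sigma+a-2)$ and $\sin\beta(s+1)=-\sin\beta(1-\sigma)$. Inserting \eqref{eq:A} and \eqref{eq:moment} therefore gives
\begin{equation}\label{eq:mhat}
\widehat m(\sigma)=v(\sigma)\,\Gamma(\sigma+2a-2)/\Gamma(\sigma).
\end{equation}
The right side is analytic along the whole interval $(2-2a,3-a)$. Indeed, the poles of $\chi(1-\sigma)$ at $0$ and $-1$ are cancelled by $1/\Gamma(\sigma)$, and the pole of $\chi(\sigma+a-2)$ at $1-a$ is cancelled because $\chi(a)=0$. By Landau's theorem, the Mellin transform of a positive measure is singular at each finite end of its interval of convergence. Hence \eqref{eq:mhat} holds on $(2-2a,3-a)$.

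For $0<\sigma<3-a$, both sides of the asserted identity now have the same Mellin transform in $\mu$, namely $v(\sigma)\Gamma(\sigma+2a-2)u^{2-2a-\sigma}$. Both are continuous in $\mu$, so they agree.
\end{proof}

For a function $F\ge0$ of a quantum disk with labelled sides, write
\[
\widehat F(\mu_1,\mu_2)=\CM[e^{-\mu_1\ell_1-\mu_2\ell_2}F].
\]
Let $F'$ be the sum of $F$ over the components between $\eta$ and the first side, averaged over $\eta$. In this definition each component inherits its first side from the disk.

\begin{lemma}\label{lem:step}
If $\widehat F$ is homogeneous of degree $-\theta$, then so is $\widehat{F'}$, and $\widehat{F'}(1,\cdot)=T\big(\widehat F(1,\cdot)\big)$.
\end{lemma}

\begin{proof}
By the Mecke formula for the Poisson process of beads,
\[
\CN\Big[e^{-\mu_1\ell_1-t\ell_2}\sum_{\rm beads}F\Big]=\int_0^\infty\mathsf t\,\widehat F(\mu_1,t)\,e^{-\mathsf t\Phi(\mu_1,t)}\,d\mathsf t=\frac{\widehat F(\mu_1,t)}{\Phi(\mu_1,t)^2}.
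\]
Combining this with (Q1) and Lemma~\ref{lem:m}, we get
\[
\widehat{F'}(\mu_1,\mu_2)=\int_0^\infty k(\mu_2/t)\,t^{2a-3}\,\frac{\widehat F(\mu_1,t)}{\Phi(\mu_1,t)^2}\,dt .
\]
Both claims follow, since $\Phi$ is homogeneous of degree $a-1$.
\end{proof}

\subsection{From quantum to Euclidean sizes}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Decorate a quantum disk with an independent $\CLE_{\kappa'}$ and build the bubbles in it. Let $F_n$ be the average over the CLE of $\sum_{D\in\CB_n}w(D)^2\mathcal A(D)^{q/2}$, where $\mathcal A$ is quantum area. Then
\[
\widehat F_0(\mu_1,\mu_2)=c\,\CM[\ell^qe^{-\mu_1\ell_1-\mu_2\ell_2}]=c'\int_0^1(\tau\mu_1+(1-\tau)\mu_2)^{-\theta}\,d\tau .
\]
As $0<\theta<1$, this gives $\widehat F_0(1,\cdot)\le Cg_q$.

Exchanging the labels of the two sides acts on $\widehat F(1,\cdot)$ as $J$. By Lemma~\ref{lem:step} and our labelling convention, summing over the children of type I therefore acts as $TJ$. Now let $\kappa'=6$. The pockets are the components between an $\SLE_6$ and the second side, so by symmetry summing over them acts as $JTJ$. In each pocket, the children of type II are again the components between an $\SLE_6$ and the second side. Summing over them thus acts as $(JTJ)^2=JT^2J$.

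Given the exploration and the field, the children carry independent CLEs. Hence $\widehat F_{n+1}(1,\cdot)=L\widehat F_n(1,\cdot)$, and
\[
\CM[e^{-\ell}F_n]\le CL^ng_q(1).
\]
Since $\ell_1e^{-2\ell}\le e^{-\ell}$, (Q2) gives
\begin{equation}\label{eq:LF}
\mathrm{LF}[e^{-2\ell}F_n]\le CL^ng_q(1).
\end{equation}
By conformal invariance, the bubbles in this embedding are those of a CLE in $(\h,0,\infty)$ that is independent of the field $h$.

Let $K\subseteq\h$ be compact, and choose a domain $U$ with $K\subseteq U\Subset\h$. Write $h=h^0+\mathfrak h$, where $h^0$ is a zero boundary GFF on $U$ independent of $\mathfrak h$, and $\mathfrak h$ is continuous in $U$. The length $\ell$ is determined by $\mathfrak h$. For large $C$, the event $\{\ell\le C,\ \inf_K\mathfrak h\ge-C\}$ has positive measure. By (Q3),
\[
\mathrm{LF}\big[e^{-2\ell}\mathcal A_h(B(z,r))^{q/2}\big]\ge cr^{d(q)}\qquad\text{whenever }B(z,r)\subseteq K .
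\]
Condition on the CLE, and apply this to an inscribed ball of each bubble contained in $K$. With \eqref{eq:LF} we obtain
\[
\mathbf E\Big[\sum_{D\in\CB_n,\ D\subseteq K}w(D)^2\inr(D)^{d(q)}\Big]\le C_KL^ng_q(1).
\]
The right side is summable in $n$, so the sum inside the expectation tends to $0$ almost surely. A conformal map from $\h$ to $D_0$ changes the inradii of subsets of $K$ by bounded factors. Exhausting $\h$ by compact sets proves \eqref{eq:criterion}.
\end{proof}

\section{Contraction of the transfer operator}\label{sec:contraction}

We have $d(q)>\ddbl$ for $q\in(a-1,1]$. So Propositions~\ref{prop:criterion} and~\ref{prop:transfer} with $p=1$ already give $\ar\le\ag\le d_*(\kappa')$. It remains to estimate the operators.

\subsection{General \texorpdfstring{$\kappa'$}{kappa'}}

\begin{proposition}\label{prop:strict}
For every $a\in(1,2)$ there is $q\in(a-1,1)$ with $\rho(q)<1$.
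\end{proposition}

We begin at $q=1$, where $\theta=2-a$. For $i=1,2$, let
\[
u_i(y)=\CM[\ell_ie^{-\ell_1-y\ell_2}]=\partial_i\Phi(1,y).
\]
These functions are positive and continuous on $[0,\infty)$, and $Ju_1=u_2$. By \eqref{eq:Phi}, $u_1(y)\sim y^{a-2}$ and $u_2(y)\sim(a-1)y^{a-2}$ as $y\to\infty$.

\begin{lemma}\label{lem:gain}
We have $Tu_1=u_1$. The function $u_2-Tu_2$ is bounded below by a positive constant on every bounded interval.
\end{lemma}

\begin{proof}
The first sides of the beads add up to the first side of the disk. So the first claim is Lemma~\ref{lem:step} with $F=\ell_1$.

For the second claim, let $0<\sigma<2-a$, put $x=\sigma+a-2$, and let $\psi(s)=s/\sin\beta s$. Applying \eqref{eq:moment} at $\sigma-1$ gives
\[
\widetilde u_2(\sigma)=\Gamma(\sigma)\,\CM[e^{-\ell_1}\ell_2^{1-\sigma}]=\frac{\pi\sin\pi a}{\sin\pi x}\,\chi(1-\sigma)\,\psi(a-1-x).
\]
Next, $u_2/\phi^2=-(1/\phi)'$. By parts, $\int_0^\infty t^su_2(t)\phi(t)^{-2}dt=sA(s)$ for $0<s<a-1$, and this extends analytically to $-1<s<a-1$. We take $s=\sigma+2a-3=a-1+x$, for which $\sin\beta(s+1)=-\sin\beta x$. Then
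\[
\widetilde{Tu_2}(\sigma)=v(\sigma)\,sA(s)=\frac{\pi\sin\pi a}{\sin\pi x}\,\chi(1-\sigma)\,\psi(a-1+x).
\]
So $u_2-Tu_2$ has Mellin transform $\chi(1-\sigma)G(x)$, where
\[
G(x)=\pi|\sin\pi a|\,\frac{\psi(a-1+x)-\psi(a-1-x)}{\sin\pi x}.
\]
For $|s|<a$ we have $\psi(s)=\int_\R e^{st}\varpi(t)\,dt$, where $\varpi$ is a positive multiple of a centered logistic density. Therefore, for $|x|<1$,
\[
G(x)=2\pi|\sin\pi a|\,\frac{x}{\sin\pi x}\int_0^\infty\sinh((a-1)t)\,\varpi(t)\int_{-t}^te^{x\tau}\,d\tau\,dt .
\]
The factor $x/\sin\pi x$ is also the Laplace transform of a positive multiple of a logistic density. Hence $G(x)=\int e^{xt}\nu(dt)$ for a non-zero positive measure $\nu$ on $\R$. By \eqref{eq:chi} and uniqueness of Mellin transforms,
\[
(u_2-Tu_2)(y)=\int_\R\lambda(ye^{-t})\,e^{(a-2)t}\,\nu(dt).
\]
The right side is positive and continuous on $[0,\infty)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strict}]
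For $t\in(0,1)$, let $g=u_1+tu_2$, so that $g\asymp g_1$. By Lemma~\ref{lem:gain},
\[
g-S_1g=(1-t)(u_1-u_2)+(u_2-Tu_2).
\]
Since $a-1<1$, there are $Y,c>0$ with $u_1-u_2\ge cg_1$ on $[Y,\infty)$. If $t$ is close enough to $1$, the right side is also bounded below by a positive constant on $(0,Y]$. Thus $S_1g\le\varrho g$ for some $\varrho<1$.

Fix $q_0\in(a-1,1)$ and let $\theta_0=q_0+1-a$. As $\phi\ge1$ and $g_{q_0}\le1$, we have $S_{q_0}g_{q_0}(y)\le v(\theta_0)y^{-\theta_0}$. The function $S_{q_0}g_{q_0}$ is also bounded, because $k$ is bounded and $\phi(r)\sim r^{a-1}$ at infinity. Hence $S_{q_0}g_{q_0}\le Cg_{q_0}$.

Let $q=1-\epsilon+\epsilon q_0$ and $\bar g=g^{1-\epsilon}g_{q_0}^\epsilon$, so that $\bar g\asymp g_q$. H\"older's inequality gives $S_q\bar g\le\varrho^{1-\epsilon}C^\epsilon\bar g$. So $\rho(q)<1$ for small $\epsilon>0$.
\end{proof}

This completes the proof of Theorem~\ref{thm:general}.

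\subsection{The resistance exponent for \texorpdfstring{$\kappa'=6$}{kappa'=6}}

From now on $a=3/2$ and $d(q)=(5q-q^2)/3$. The identity $\sin3x=4\sin x\sin(\frac\pi3-x)\sin(\frac\pi3+x)$ reduces \eqref{eq:v} to
\[
v(\sigma)=\frac{\sqrt3}{2\sin(2\pi\sigma/3)},\qquad\text{so that}\qquad k(z)=\frac{c_0}{1+z^{3/2}},\quad c_0=\frac{3\sqrt3}{4\pi}.
\]
Also $\phi(u^2)=(1+u+u^2)/(1+u)$, which gives $\phi(t)^2\ge1+t$.

\begin{proof}[Proof of the first bound in Theorem~\ref{thm:six}]
Take $q=0.77$, so that $\theta=0.27$, and let $\Lambda=1.617$. We claim that $Tg_q\le\Lambda g_q$. Using $g_q(t)\le t^{-\theta}$ and $\phi(t)^2\ge t$, we get
\[
Tg_q(y)\le v(\theta)y^{-\theta},\qquad\text{where } v(0.27)=1.6162\ldots<\Lambda .
\]
Using instead $k\le c_0$ and $\phi(t)^2\ge1+t$, we get
\begin{align*}
Tg_q(y)&\le c_0\Big(\log2+\frac1\theta-\int_0^1\frac{r^\theta}{1+r}\,dr\Big)\\
&\le c_0\Big(\log2+\frac1\theta-\frac{2+\theta}{(1+\theta)(3+2\theta)}\Big)=1.609\ldots<\Lambda .
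\end{align*}
The second step is Jensen's inequality for the density $(1+\theta)r^\theta$ on $(0,1)$. This proves the claim.

Since $Jg_q=g_q$, it follows that $Lg_q\le(p^2\Lambda+(1-p)^2\Lambda^2)g_q$. For $p=\Lambda/(1+\Lambda)$, the factor equals $\Lambda^2/(1+\Lambda)=2.614689/2.617<1$. Propositions~\ref{prop:criterion} and~\ref{prop:transfer} now give $\ar\le d(0.77)=1.0857$.
\end{proof}

\subsection{The geodesic exponent for \texorpdfstring{$\kappa'=6$}{kappa'=6}}

\begin{proof}[Proof of the second bound in Theorem~\ref{thm:six}]
Take $q=11/12$, so that $\theta=5/12$ and $d(q)=539/432$. We must show that $\rho(q)<1$. With respect to the finite measure $\mathfrak m(dr)=c_0r^{\theta-1}\phi(r)^{-2}dr$, the operator $S_q$ has kernel $(1+(ry)^{3/2})^{-1}\le1$. Therefore
\[
S_q^ng_q(1)\le\|S_q^{n-1}g_q\|_{L^1(\mathfrak m)}\le CH^{n-1},
\]
where $H$ is the Hilbert--Schmidt norm of $S_q$ on $L^2(\mathfrak m)$. We will show that $H<1$.

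In the variable $r=e^{2x}$, the measure $\mathfrak m$ becomes $e^{-x/6}P(x)\,dx$, where $P(x)=2c_0\sinh^2(x)/\sinh^2(3x/2)$ is even. A keyhole contour gives, for $|\operatorname{Re}\tau|<1$,
\begin{align*}
N(\tau):=\int_\R e^{\tau x}P(x)\,dx&=2c_0\int_0^\infty\frac{u^\tau(1+u)^2}{(1+u+u^2)^2}\,du\\
&=\frac{2\sin(\pi\tau/3)+\sqrt3\,\tau\cos(\pi\tau/3)}{\sin\pi\tau}.
\end{align*}
In particular,
\[
N(0)^2=\Big(\frac23+\frac{\sqrt3}\pi\Big)^2>1.4835,\qquad N(1/6)^2<1.5957,\qquad \frac{N''(0)}{2N(0)}<1.3 .
\]
We have $H^2=\int_\R e^{-t/6}(1+e^{3t})^{-2}(P*P)(t)\,dt$. Since $P*P$ is even, we may replace its coefficient by the even part of that coefficient. This is at most
\[
\frac{e^{|t|/6}}2\cdot\frac{1+e^{6t}}{(1+e^{3t})^2}\le\cosh(t/6)-\frac{e^{-|t|/6}}2-\frac{e^{3t}}{(1+e^{3t})^2}.
\]
Applying Parseval's identity to the last two terms, we obtain
\begin{equation}\label{eq:HS}
H^2\le N(1/6)^2-\frac1\pi\int_0^\infty\Big(\frac6{1+36\xi^2}+\frac{\pi\xi}{9\sinh(\pi\xi/3)}\Big)N(i\xi)^2\,d\xi .
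\end{equation}
The integrand is non-negative, so we may restrict the integral to $[0,\xi_0]$, where $\xi_0=1.3^{-1/2}$. On this interval, $\cos x\ge1-x^2/2$ gives $N(i\xi)\ge N(0)(1-1.3\xi^2)\ge0$. The second term in the bracket is decreasing and exceeds $0.29$ at $\xi_0$. Finally,
\begin{gather*}
\int_0^{\xi_0}\frac{6(1-1.3\xi^2)^2}{1+36\xi^2}\,d\xi=\Big(1+\frac{1.3}{36}\Big)^2\arctan(6\xi_0)-\frac{\xi_0}6\Big(\frac{13}6+\frac{1.69}{36}\Big)>1.161,\\
0.29\int_0^{\xi_0}(1-1.3\xi^2)^2\,d\xi=0.29\cdot\frac{8\xi_0}{15}>0.135 .
\end{gather*}
Inserting these bounds in \eqref{eq:HS} gives $H^2<1.5957-1.4835\cdot1.296/\pi<0.99$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99, 1999.

\bibitem{AMY} V.~Ambrosio, J.~Miller, and Y.~Yuan. Multiple $\SLE_\kappa$ from $\CLE_\kappa$. arXiv:2503.08958.

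\bibitem{AMYtight} V.~Ambrosio, J.~Miller, and Y.~Yuan. Tightness of approximations to metrics on non-simple conformal loop ensemble gaskets. arXiv:2507.15589.

\bibitem{AG} M.~Ang and E.~Gwynne. Liouville quantum gravity surfaces with boundary as matings of trees. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem{AHS1} M.~Ang, N.~Holden, and X.~Sun. Conformal welding of quantum disks. \emph{Electron. J. Probab.} 28, 2023. arXiv:2009.08389.

\bibitem{AHS2} M.~Ang, N.~Holden, and X.~Sun. Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77, 2024.

\bibitem{BP} N.~Berestycki and E.~Powell. \emph{Gaussian free field and Liouville quantum gravity}. Cambridge University Press.

\bibitem{DHS} M.~Damron, J.~Hanson, and P.~Sosoe. Strict inequality for the chemical distance exponent in two-dimensional critical percolation. \emph{Comm. Pure Appl. Math.} 74, 2021.

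\bibitem{DMMY} I.~\DJ ankovi\'c, M.~Markering, J.~Miller, and Y.~Yuan. The scaling limit of random walk and the intrinsic metric on planar critical percolation. arXiv:2604.14122.

\bibitem{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on trees and networks}. Cambridge University Press, 2016.

\bibitem{IG1} J.~Miller and S.~Sheffield. Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Related Fields} 164, 2016.

\bibitem{IG2} J.~Miller and S.~Sheffield. Imaginary geometry II: reversibility of $\SLE_\kappa(\rho_1;\rho_2)$ for $\kappa\in(0,4)$. \emph{Ann. Probab.} 44, 2016.

\bibitem{IG3} J.~Miller and S.~Sheffield. Imaginary geometry III: reversibility of $\SLE_\kappa$ for $\kappa\in(4,8)$. \emph{Ann. of Math.} 184, 2016.

\bibitem{MSW} J.~Miller, S.~Sheffield, and W.~Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181, 2021.

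\bibitem{MW} J.~Miller and H.~Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.

\bibitem{MYgeo} J.~Miller and Y.~Yuan. Existence and uniqueness of the conformally covariant geodesic metric on non-simple conformal loop ensemble gaskets. arXiv:2508.10470.

\bibitem{MY} J.~Miller and Y.~Yuan. Existence and uniqueness of the canonical Brownian motion in non-simple conformal loop ensemble gaskets. arXiv:2512.04807.

\bibitem{NQSZ} P.~Nolin, W.~Qian, X.~Sun, and Z.~Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.

\bibitem{Sch} O.~Schramm. Conformally invariant scaling limits: an overview and a collection of problems. \emph{Proceedings of the ICM 2006}, Vol.~I.

\bibitem{She} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.

\end{thebibliography}

\end{document}
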